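\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Minimizing sequences of the Calabi functional]{On the convergence of minimizing sequences of the Calabi functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold. We prove that if a K\"ahler class on $X$ contains an extremal metric, then every minimizing sequence of the Calabi functional converges to this metric in $L^1$, modulo automorphisms. We assume no symmetry and no bound on curvature, entropy or potentials.

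For a cscK class we prove a sharp quantitative version: the $L^1$ distance from any K\"ahler metric to the cscK metric, modulo automorphisms, is at most a constant times the $L^2$ norm of $S-\bar S$. When a polarized manifold degenerates to a smooth cscK manifold, we show that every minimizing sequence converges to the latter, modulo diffeomorphisms.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Motivation}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$ and volume $V=\int_X\omega^n$. Let $\cH$ be the space of smooth potentials $\varphi$ with $\omega_\varphi=\omega+\ddc\varphi>0$. Calabi (\cite{Cal82}) proposed to find a canonical metric in $[\omega]$ by minimizing
\[
Ca(\varphi)=\left(\frac1V\int_X(S(\varphi)-\bar S)^2\,\omega_\varphi^n\right)^{1/2},
\]
where $S$ is the scalar curvature and $\bar S$ is its average. The critical points of $Ca^2$ are the extremal metrics, and they are global minimizers (\cite{Don05}, \cite{Chen09}).

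This variational problem raises two questions. What is the infimum, and what happens to the metrics that approach it?

Donaldson (\cite{Don05}) conjectured an answer to the first question in terms of test configurations. Xia (\cite{Xia21}) extended $Ca$ to the finite energy space $\cE^2$ and proved the version of this conjecture for geodesic rays. Hisamoto (\cite{His26}) recently proved the original version.

This paper is about the second question. In Donaldson's picture (\cite{Don04}, \cite{Don05}), minimization should lead to the extremal metric when there is one, and otherwise to a canonical metric on a degeneration of $X$. The classical tool for testing this is the Calabi flow. However, the flow produces only special minimizing sequences, and it can become singular in finite time even on projective space (\cite{OAI26}).

For a general minimizing sequence there is a basic difficulty, already when $\omega$ is cscK. Convexity of the K-energy $M$ gives
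\[
M(\varphi)-M(0)\le Ca(\varphi)\,d_2(0,\varphi)\,,
\]
whereas coercivity of $M$ controls the weaker distance $d_1$. The mismatch is real. For $n\ge3$ there are minimizing sequences with unbounded energy, entropy and diameter (Proposition~\ref{prop:example}). So the compactness theorems of \cite{BBEGZ19} and \cite{CC21} do not apply.

\subsection*{Statement of the main result}
Let $G=\Aut_0(X)$. The $L^1$ norm of a differential form is taken with respect to $\omega$.

\begin{theorem}\label{thm:main}
Assume that $\omega$ is extremal. Let $\varphi_j\in\cH$ be any sequence with $Ca(\varphi_j)\to\inf_{\cH}Ca$. Then there are $g_j\in G$ such that
\[
g_j^*\omega_{\varphi_j}\to\omega\,,\qquad g_j^*\omega_{\varphi_j}^n\to\omega^n\qquad\text{in }L^1\,.
\]
\end{theorem}

Note that the metric tensors converge strongly, and not only as currents. In a cscK class we obtain an inequality valid on all of $\cH$.

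\begin{theorem}\label{thm:quant}
Assume that $\omega$ is cscK. There is a constant $C=C(X,\omega)$ such that for all $\varphi\in\cH$,
\[
\inf_{g\in G}\left(\|g^*\omega_\varphi-\omega\|_{L^1}^2+\|g^*\omega^n_\varphi-\omega^n\|_{L^1}^2\right)
\le C\int_X\min\left\{|S(\varphi)-\bar S|,|S(\varphi)-\bar S|^2\right\}\omega_\varphi^n\,.
\]
\end{theorem}

In particular,
\[
\inf_{g\in G}\|g^*\omega_\varphi-\omega\|_{L^1}\le C\,Ca(\varphi)\,.
\]
Small smooth perturbations of $\omega$ transverse to its $G$-orbit show that the power of $Ca$ is optimal. The theorem also shows that smallness of $S-\bar S$ in $L^1$ already forces a metric to be close to a cscK metric.

In the next result the complex structure is allowed to jump.

\begin{theorem}\label{thm:jump}
Let $(X,L)$ be a polarized manifold with complex structure $J$. Assume that it has a test configuration whose central fibre $(X_0,L_0)$ is smooth and carries a cscK metric $\omega_0\in c_1(L_0)$. Let $J_0$ be the complex structure of $X_0$. Then for every minimizing sequence $\omega_j\in c_1(L)$ of $Ca$, there are diffeomorphisms $f_j:X_0\to X$ such that
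\[
f_j^*J\to J_0\quad\text{in }C^\infty\,,\qquad f_j^*\omega_j\to\omega_0\,,\quad f_j^*\omega_j^n\to\omega_0^n\quad\text{in }L^1\,.
\]
\end{theorem}

The assertions on volume forms in Theorems~\ref{thm:main} and \ref{thm:jump} are proved for minimizing sequences in $\cE^2$. So they also apply to the weak Calabi flow with arbitrary initial value.

All three results rest on a compactness theorem. Its simplest form is the following.

\begin{theorem}\label{thm:compact}
Let $\omega$ be any K\"ahler form and let $\varphi_j\in\cH$. Assume that the densities $\omega_{\varphi_j}^n/\omega^n$ are uniformly integrable and that, for some constant $K$,
\[
\int_X\left(|S(\varphi_j)-\bar S|-K\right)_+\omega_{\varphi_j}^n\to0\,.
\]
Then along a subsequence, $\omega_{\varphi_j}\to\omega_\psi$ and $\omega_{\varphi_j}^n\to\omega_\psi^n$ in $L^1$, where $\psi\in W^{4,p}$ for all $p<\infty$ and $\omega_\psi>0$. If $K=0$, then $\omega_\psi$ is a smooth cscK metric.
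\end{theorem}

Let us describe the proof. A small part of the volume of $\omega_{\varphi_j}$ may lie where $\varphi_j$ is extremely negative. The bound on $Ca$ says little about variations that move this part a long way. So we compare $\varphi_j$ only with the envelopes $P(\varphi_j+T,w)$, which leave the metric unchanged on the deep part and replace the rest by a given metric $\omega_w$. The entropy of the deep part then cancels exactly. This yields a decay estimate for the deep volume, which allows us to discard it. The resulting compactness theorem is local. To make it global, we use that the sublevel sets of Xia's extended Calabi functional are connected.

\subsection*{Relations to other results}
For the Calabi flow, convergence from initial values near a cscK or extremal metric is studied in \cite{CH08} and \cite{HZ12}, and convergence under curvature assumptions in \cite{LWZ18}. In a cscK class, the weak Calabi flow converges in $d_1$ by \cite{BDL17} and \cite{BDL20}. Sz\'ekelyhidi (\cite{Sze09}) described symmetric minimizing sequences on a ruled surface.

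Chen--Sun (\cite{CS14}) proved that a polarized manifold has at most one smooth cscK limit. Theorem~\ref{thm:jump} shows that, when this limit comes from a test configuration, every minimizing sequence reaches it.

Chen--Cheng (\cite{CC21}) proved compactness under bounds on the entropy and on $\sup|S|$. Theorem~\ref{thm:compact} weakens both assumptions, and their estimate is used in its proof. When $n\le2$, the entropy controls $d_2$ (\cite{DGL21}), so the mismatch above does not arise. To my knowledge, no convergence theorem for arbitrary minimizing sequences was known when $n\ge3$.

Several of our tools come from earlier work. The calculus of envelopes is due to Darvas and Darvas--Rubinstein (\cite{Dar17}, \cite{DR16}). The use of an auxiliary Monge--Amp\`ere equation in Lemma~\ref{lma:flux} follows an idea of \cite{CC21} and \cite{GPT23}. The truncation argument is modelled on \cite{BG89} and \cite{BL83}. The degree argument in Section~\ref{subsec:smooth} uses the same twisting form as \cite{His26}, for a different equation. The passage from compactness to a sharp inequality follows the scheme of \cite{BE91}.

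\section{Preliminaries on K\"ahler potentials, Mabuchi geometry and the Calabi flow}

Set $\mu=\omega^n/V$ and $\MA(u)=\omega_u^n/V$. The total variation norm of a measure is written $\|\cdot\|$. For the standard facts of pluripotential theory we refer to \cite{GZ17}. These include the comparison principle, the mixed Monge--Amp\`ere inequality and Ko{\l}odziej's existence and stability theorems. We also use the H\"ormander--Tian inequality: there are $\alpha_0,C>0$ such that
\begin{equation}\label{eq:alpha}
\int_Xe^{\alpha_0|w|}\,\mu\le C\qquad\text{for all $\omega$-psh $w$ with }\sup w=0\,.
\end{equation}

\subsection{Functionals}
Let $u,v$ be bounded $\omega$-psh functions and let $\beta$ be a smooth closed real $(1,1)$-form. The functionals $E$ and $E_\beta$ vanish at $0$ and satisfy
\begin{equation}\label{eq:cocycle}
\begin{aligned}
E(v)-E(u)&=\frac1{(n+1)V}\sum_{i=0}^n\int_X(v-u)\,\omega_u^i\wedge\omega_v^{n-i}\,,\\
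E_\beta(v)-E_\beta(u)&=\frac1V\sum_{i=0}^{n-1}\int_X(v-u)\,\beta\wedge\omega_u^i\wedge\omega_v^{n-1-i}\,.
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{eq:Eomega}
(n+1)E(u)=E_\omega(u)+\int_Xu\,\MA(u)\,.
\end{equation}
If $\MA(u)=F\mu$, the entropy of $u$ is $H(u)=\int_XF\log F\,\mu$. The K-energy is
\[
M=H+\cJ\,,\qquad\cJ:=\bar SE-E_{\Ric\omega}\,.
\]
We also set
\[
I(u,v)=\int_X(u-v)(\MA(v)-\MA(u))\,,\qquad I(u)=I(u,0)\,.
\]
The functional $I$ satisfies the triangle inequality up to a dimensional factor (\cite{BBEGZ19} Theorem~1.8).

Let $d_p$ be the Darvas metric on $\cE^p$. By \cite{Dar15}, $d_p(u,v)^p$ is comparable to $\int_X|u-v|^p(\MA(u)+\MA(v))$. Moreover,
\[
d_1(u,v)=E(u)+E(v)-2E(P(u,v))\,,
\]
where $P(u,v)$ is the largest $\omega$-psh function below $\min(u,v)$.

\begin{lemma}\label{lma:holder}
Let $\kappa=2^{-n}$ and $\rho(u,v)=I(u,v)^\kappa(I(u)+I(v))^{1-\kappa}$.
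\begin{enumerate}
\item We have
\[
\Big|E(u)-E(v)-\int_X(u-v)\mu\Big|+\Big|\cJ(u)-\cJ(v)-\int_X(u-v)(\bar S-S(0))\mu\Big|\le C\rho(u,v)\,.
\]
\item Let $\lambda_j\ge1$. Assume that $I(u_j)=O(\lambda_j)$, and that $I(u_j,v_j)$ and $E(u_j)-E(v_j)$ are $o(\lambda_j)$. Then $d_1(u_j,v_j)$ and $\cJ(u_j)-\cJ(v_j)$ are $o(\lambda_j)$. If $\lambda_j$ is bounded, then also $\MA(u_j)-\MA(v_j)\to0$ weakly.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=(u+v)/3$ and $\|\mathrm df\|_z^2=\int_X\mathrm df\wedge\mathrm d^cf\wedge\omega_z^{n-1}$. Concavity of $E$ gives $I(z)\le C(I(u)+I(v))$. So by \cite{BBEGZ19} Lemma~1.9,
\begin{equation}\label{eq:grad}
\begin{gathered}
\|\mathrm d(u-v)\|_z^2\le C\,I(u,v)^{2\kappa}(I(u)+I(v))^{1-2\kappa}\,,\\
\|\mathrm du\|_z^2+\|\mathrm dv\|_z^2\le C(I(u)+I(v))\,.
\end{gathered}
\end{equation}
In \eqref{eq:cocycle}, replace the factors $\omega_u,\omega_v$ by $\omega$ one at a time. By integration by parts and the Cauchy--Schwarz inequality, each replacement costs at most $C\|\mathrm d(u-v)\|_z(\|\mathrm du\|_z+\|\mathrm dv\|_z)$. This proves (1).

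In (2), we have $\rho(u_j,v_j)=o(\lambda_j)$. By (1), \eqref{eq:grad} and the Poincar\'e inequality, $\|u_j-v_j\|_{L^1(\mu)}=o(\lambda_j)$. The assertion on $\cJ$ follows from (1). Next let $w_j=\max(u_j,v_j)$. Then
\[
I(u_j,w_j)+I(w_j,v_j)=I(u_j,v_j)\,,\qquad d_1(u_j,v_j)\le2E(w_j)-E(u_j)-E(v_j)\,,
\]
so (1) also gives the assertion on $d_1$. The last assertion follows from \eqref{eq:grad} after one integration by parts.
\end{proof}

For $\varphi\in\cH$ with $\MA(\varphi)=F\mu$, set $\mathsf h(\varphi)=\|\sqrt F-1\|_{L^2(\mu)}$. Then
\[
\mathsf h(\varphi)^2\le\|\MA(\varphi)-\mu\|\le2\mathsf h(\varphi)\,.
\]
The next lemma reduces all our theorems to statements about volume forms.

\begin{lemma}\label{lma:tensor}
We have $\int_X|\omega_\varphi-\omega|_\omega\,\mu\le C_n\mathsf h(\varphi)$.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_n$ be the eigenvalues of $\omega_\varphi$ with respect to $\omega$. Then $\int\sum a_i\,\mu=n$ and $\sum\sqrt{a_i}\ge nF^{1/2n}$. Hence
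\[
\int_X\sum_i(\sqrt{a_i}-1)^2\mu\le2n\int_X\Big(1-F^{1/2n}+\frac{F-1}{2n}\Big)\mu\le C_n\mathsf h(\varphi)^2\,.
\]
Now write $a_i-1=(\sqrt{a_i}-1)(\sqrt{a_i}+1)$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Geodesics and envelopes}
Let $\xi_\varphi(\psi)$ denote the initial velocity of the weak geodesic from $\varphi$ to $\psi$, parametrized by $[0,1]$. It is increasing in $\psi$, and $\xi_\varphi(\psi+c)=\xi_\varphi(\psi)+c$ for $c\in\mathbb R$. So $\xi_\varphi$ is $1$-Lipschitz for the sup norm. We use the following facts.

\smallskip
(G1) Assume that $\varphi,\psi$ have bounded Laplacians. Then
\[
d_p(\varphi,\psi)=\|\xi_\varphi(\psi)\|_{L^p(\MA(\varphi))}\,,\qquad E(\psi)-E(\varphi)=\int_X\xi_\varphi(\psi)\,\MA(\varphi)\,.
\]
By uniform approximation, both formulas extend to continuous $\psi$. If $\varphi,\psi\in\cH$, the law of $\xi_\varphi(\psi)$ under $\MA(\varphi)$ equals the law of $-\xi_\psi(\varphi)$ under $\MA(\psi)$. See \cite{Dar15}, \cite{Ber18}.

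\smallskip
(G2) Let $\varphi,w\in\cH$ and $T\in\mathbb R$. Then $\psi=P(\varphi+T,w)$ has bounded Laplacian. The contact set $\Lambda=\{\psi=\varphi+T\}$ equals $\{\xi_\varphi(w)\ge T\}$, and
\[
\MA(\psi)=\mathbf 1_\Lambda\MA(\varphi)+\mathbf 1_{\{\psi=w\}\setminus\Lambda}\MA(w)\,,\qquad\xi_\varphi(\psi)=\min(\xi_\varphi(w),T)\,.
\]
See \cite{DR16}, \cite{Dar17}. The last formula follows from the description of the contact sets, since $P(\varphi+s,\psi)=P(\varphi+\min(s,T),w)$.

\smallskip
(G3) For $\varphi\in\cH$, continuous $\omega$-psh functions $\psi,\psi'$ and $p=1,2$,
\[
\|\xi_\varphi(\psi)-\xi_\varphi(\psi')\|_{L^p(\MA(\varphi))}\le d_p(\psi,\psi')\,.
\]
To see this, we may assume that $\psi,\psi'\in\cH$. For $p=1$, compare both velocities with $\xi_\varphi(P(\psi,\psi'))$ and use (G1). For $p=2$, recall that $\cE^2$ is a Hadamard space (\cite{Dar17}), so the two geodesics are at distance at most $t\,d_2(\psi,\psi')$ at time $t$. They are of class $C^1$. Moreover, $t^{-1}d_2(\varphi+ta,\varphi+ta')\to\|a-a'\|_{L^2(\MA(\varphi))}$ as $t\to0$ for smooth $a,a'$. So it suffices to approximate the two velocities uniformly by smooth functions.

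\smallskip
(G4) Let $\beta$ be a K\"ahler form and let $\bar\beta=\int_X\tr_\omega\beta\,\mu$. For $r\ge0$, set
\[
M_r=M+r(E_\beta-\bar\beta E)\,,\qquad s_r(\varphi)=S(\varphi)-\bar S-r(\tr_{\omega_\varphi}\beta-\bar\beta)\,.
\]
Then for $\varphi,\psi\in\cH$,
\[
M_r(\psi)\ge M_r(\varphi)-\int_Xs_r(\varphi)\,\xi_\varphi(\psi)\,\MA(\varphi)\,.
\]
See \cite{Chen09}, \cite{BB17}, \cite{BDL20}.

\smallskip
(G5) Let $\psi$ be a bounded $\omega$-psh function such that $\MA(\psi)$ has bounded density. Then $\psi$ is a uniform limit of potentials in $\cH$ whose densities converge boundedly and almost everywhere. Indeed, one mollifies the density and applies the theorems of Yau and Ko{\l}odziej. The functionals $H$, $I$ and $M$ converge along this approximation. In particular, (G4) holds for such $\psi$.

\subsection{Weak Calabi flow}
The K-energy extends to a convex lsc functional on $\cE^2$, and $\cJ$ is continuous there. Every $\phi\in\cE^2$ is a $d_2$-limit of smooth potentials along which $M$ converges. See \cite{BDL17}. Following \cite{Xia21}, we extend $Ca$ to $\cE^2$ by
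\begin{equation}\label{eq:slope}
Ca(\phi)=\sup_{v\neq\phi}\frac{(M(\phi)-M(v))_+}{d_2(\phi,v)}\,,
\end{equation}
with $Ca(\phi)=\infty$ if $M(\phi)=\infty$. This functional is lsc and agrees with the previous one on $\cH$.

The weak Calabi flow $\phi\mapsto\phi_t$ is the gradient flow of $M$ on $\cE^2$. It is a continuous semigroup of $1$-Lipschitz maps, and $Ca$ decreases along it. By \cite{AGS08} Theorem~4.3.2,
\begin{equation}\label{eq:brezis}
Ca(\phi_t)^2\le Ca(v)^2+t^{-2}d_2(\phi,v)^2\qquad\text{for all }\phi,v\in\cE^2\,,\ t>0\,.
\end{equation}

\begin{lemma}\label{lma:sublevel}
Let $c>0$.
\begin{enumerate}
\item The set $\{Ca<c\}\subseteq\cE^2$ is path connected if it is non-empty.
\item On $\{Ca\le c\}$, the map $\MA$ is continuous from $d_2$ to total variation.
\item If $Ca(\phi)<\infty$ and $\eta>0$, there is $\varphi\in\cH$ with $\|\MA(\varphi)-\MA(\phi)\|\le\eta$ and
\[
M(v)\ge M(\varphi)-Ca(\phi)\,d_2(\varphi,v)-\eta\qquad\text{for all }v\in\cE^2\,.
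\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Join two points $\phi,v$ of the set by a geodesic, and apply the flow to this geodesic for a time $t$. By \eqref{eq:brezis}, the resulting path lies in $\{Ca<c\}$ when $t$ is large. Its endpoints are joined to $\phi$ and $v$ by flow lines, which stay in the set.

(2) Suppose that probability measures $\nu_i$ converge weakly to $\nu$, and that their entropies converge to the finite entropy of $\nu$. Pinsker's inequality gives
\[
\tfrac18\|\nu_i-\nu\|^2\le\tfrac12\mathrm{Ent}(\nu_i)+\tfrac12\mathrm{Ent}(\nu)-\mathrm{Ent}\big(\tfrac12(\nu_i+\nu)\big)\,.
\]
The right-hand side tends to $0$ by lower semicontinuity. By \eqref{eq:slope}, $M$ is Lipschitz on $\{Ca\le c\}$. So $H$ is continuous there, and (2) follows.

(3) Take a smooth approximation of $\phi$ along which $M$ converges. Then use \eqref{eq:slope} and the argument of (2).
\end{proof}

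\subsection{Canonical metrics and a priori estimates}\label{subsec:known}
We need four known theorems.

\smallskip
(K1) Two extremal metrics in a K\"ahler class differ by an element of $G$ (\cite{BB17}).

\smallskip
(K2) If $\omega$ is cscK, there are $c,C>0$ such that $M(u)\ge c\inf_{g\in G}I(g\cdot u)-C$ on $\cH$, where $g\cdot u$ is a potential of $g^*\omega_u$. A polarized cscK manifold is K-polystable. See \cite{BDL20}.

\smallskip
(K3) Let $\psi\in\cH$ satisfy $\MA(\psi)=e^f\mu$ and $\Delta_\psi f=\tr_{\omega_\psi}\beta'-s$, where the form $\beta'$ and the function $s$ are smooth. Then $\|f\|_\infty$ and $\|\psi-\sup\psi\|_{W^{4,p}}$ are bounded in terms of $(X,\omega)$, $p$, $\beta'$, $\|s\|_\infty$ and $H(\psi)$. See \cite{CC21}.

\smallskip
(K4) Consider initial values in $\cH$ which are bounded in $C^{3,\alpha}$ and satisfy $\omega_\varphi\ge C^{-1}\omega$. Their smooth Calabi flows exist on a common time interval. At each positive time of this interval, they form a relatively compact subset of $\cH$ in the smooth topology. See \cite{CH08}.

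\smallskip
The constants in \eqref{eq:alpha}, Lemma~\ref{lma:holder} and (K3) are uniform when the complex structure, $\omega$ and $\beta'$ vary in a set that is compact in the smooth topology. We vary the complex structure only in the proof of Theorem~\ref{thm:jump}.

\section{Compactness of almost critical potentials}\label{sec:compact}

In this section $\omega$ is arbitrary. In statements about sequences, the complex structure and $\omega$ may depend on $j$, provided that they converge smoothly to a K\"ahler structure.

\begin{definition}\label{def:critical}
Let $K\ge0$ and $0<\eps\le1$. A potential $\varphi\in\cH$ is \emph{$(K,\eps)$-critical} if there is a measurable function $q$ with $|q|\le K$ and $\int q\,\MA(\varphi)=0$, such that
\begin{equation}\label{eq:critical}
M(\psi)\ge M(\varphi)-\int_Xq\,\xi_\varphi(\psi)\,\MA(\varphi)-\eps\left(1+\|\psi-\varphi\|_\infty\right)
\end{equation}
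for all $\psi\in\cH$. We call $q$ a \emph{weight} of $\varphi$, and write $\|q\|_2$ for its norm in $L^2(\MA(\varphi))$.
\end{definition}

This condition depends only on $\omega_\varphi$, and it is preserved by $G$. By (G5), \eqref{eq:critical} extends to the envelopes in (G2). By (G4), it holds whenever $\int|S(\varphi)-\bar S-q|\,\MA(\varphi)\le\eps$.

\subsection{Decay of the deep volume}
Let $\varphi\in\cH$ with $\sup\varphi=0$. Write $\MA(\varphi)=F\mu$. For $T\ge0$, set
\[
\psi_T=P(\varphi+T,0)\,,\qquad\Lambda_T=\{\psi_T=\varphi+T\}\,,
\]
\[
\theta(T)=\int_{\Lambda_T}F\mu\,,\qquad m(T)=\int_{\{\varphi\le-T\}}F\mu\,.
\]
The sets $\Lambda_T$ decrease from $\Lambda_0=X$. Since $\Lambda_T\subseteq\{\varphi\le-T\}$, we have $\theta\le m$. By (G1) and (G2),
\begin{equation}\label{eq:basic}
D(T):=E(\psi_T)-E(\varphi)=\int_0^T\theta(s)\,\mathrm ds\,,\qquad H(\varphi)-H(\psi_T)=\int_{X\setminus\Lambda_T}F\log F\,\mu\,.
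\end{equation}
Set $\gamma=1+1/n$.

\begin{lemma}\label{lma:flux}
Let $0\le s<T$. Then
\begin{multline}\label{eq:identity}
\big(E_\omega(\psi_T)-E_\omega(\psi_s)\big)+(T-s)\theta(T)+\int_{\Lambda_s\setminus\Lambda_T}|\varphi+s|F\mu\\
=(n+1)(D(T)-D(s))\,,
\end{multline}
and the three terms on the left are non-negative. Moreover, there is an $\omega$-psh function $w$ with $\sup w=0$ such that
\begin{equation}\label{eq:flux}
(T-s)\,\theta(T)^{1/\gamma}\le\int_{\Lambda_s\setminus\Lambda_T}|w|F\mu+(n+1)(D(T)-D(s))\,.
\end{equation}
\end{lemma}

\begin{proof}
By (G2), $\int\psi_T\MA(\psi_T)=\int_{\Lambda_T}(\varphi+T)F\mu$, and similarly for $s$. So \eqref{eq:identity} follows from \eqref{eq:Eomega}. Its first term is non-negative because $\psi_s\le\psi_T$.

For \eqref{eq:flux}, we may assume that $\theta=\theta(T)>0$. Let $w$ be the bounded solution of
\[
\MA(w)=\theta^{-1}\mathbf 1_{\Lambda_T}F\mu\,,\qquad\sup w=0\,.
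\]
Set $\Sigma=V^{-1}\sum_{i=0}^{n-1}\omega_{\psi_s}^i\wedge\omega_{\psi_T}^{n-1-i}$. Integration by parts gives
\[
\int_X(\psi_T-\psi_s)\,\omega_w\wedge\Sigma=\int_X|w|\big(\MA(\psi_s)-\MA(\psi_T)\big)+E_\omega(\psi_T)-E_\omega(\psi_s)\,.
\]
By (G2), $\MA(\psi_s)-\MA(\psi_T)\le\mathbf 1_{\Lambda_s\setminus\Lambda_T}F\mu$. Together with \eqref{eq:identity}, this bounds the right-hand side by that of \eqref{eq:flux}.

On the other hand, $\MA(\psi_s)\ge\mathbf 1_{\Lambda_T}F\mu$. So the mixed Monge--Amp\`ere inequality gives $\omega_w\wedge\Sigma\ge\theta^{-1/n}\mathbf 1_{\Lambda_T}F\mu$. Since $\psi_T-\psi_s=T-s$ on $\Lambda_T$, the left-hand side is at least $(T-s)\theta^{1-1/n}\ge(T-s)\theta^{1/\gamma}$.
\end{proof}

Now assume that $\varphi$ is $(K,\eps)$-critical. By \eqref{eq:identity} with $s=0$, we have $|\cJ(\psi_T)-\cJ(\varphi)|\le CD(T)$. So \eqref{eq:critical} with $\psi=\psi_T$ gives
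\begin{equation}\label{eq:bulk}
\int_{X\setminus\Lambda_T}F\log F\,\mu\le(C+K)D(T)+\eps(1+T)\,.
\end{equation}
Insert Young's inequality $\alpha_0|w|F\le F\log F+e^{\alpha_0|w|}$ into \eqref{eq:flux}, and use \eqref{eq:alpha}. We obtain
\begin{equation}\label{eq:ode}
\theta(T)\le C_1\left(\frac{D(T)+1+\eps T}{T}\right)^\gamma,\qquad C_1=C_1(X,\omega,K)\,.
\end{equation}
Fix $c_0\in(0,1)$ with $C_1(4c_0)^{\gamma-1}\le1/2$. For any $\varphi\in\cH$, normalized by $\sup\varphi=0$, we define the \emph{scale} of $\varphi$ by
\[
\lambda(\varphi)=\inf\{s\ge1:m(s)\le c_0\}\,.
\]
It measures the depth of most of the volume and ignores the rest.

\begin{lemma}\label{lma:decay}
Let $\varphi$ be $(K,\eps)$-critical and let $\lambda=\lambda(\varphi)$. For $0<T\le\lambda/\eps$,
\[
D(T)\le C\lambda\,,\qquad\theta(T)\le C(\lambda/T)^\gamma\,,\qquad\int_{X\setminus\Lambda_T}F\log F\,\mu\le C\lambda\,,
\]
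where $C=C(X,\omega,K)$.
\end{lemma}

\begin{proof}
Let $Z=D+2\lambda$ and $T_0=\lambda/c_0$. Then $Z(T_0)\le4\lambda=4c_0T_0$. By \eqref{eq:ode}, $Z'\le C_1(Z/T)^\gamma$ for almost all $T\le\lambda/\eps$. So for $T_0\le T\le\lambda/\eps$,
\[
Z(T)^{1-\gamma}\ge Z(T_0)^{1-\gamma}-C_1T_0^{1-\gamma}\ge\tfrac12(4\lambda)^{1-\gamma}\,.
\]
This proves the first bound. The other two follow from \eqref{eq:ode} and \eqref{eq:bulk}.
\end{proof}

\begin{lemma}\label{lma:scale}
There are $\eta_0,C>0$, depending only on $(X,\omega,K)$, with the following property. If $\varphi,u\in\cH$ and $\|\MA(\varphi)-\MA(u)\|\le\eta_0$, then $\lambda(\varphi)\le C(1+I(u))$.
\end{lemma}

\begin{proof}
Normalize $\sup\varphi=\sup u=0$. Let $\nu$ be the minimum of the two measures. It has mass at least $1-\eta_0$. For $s>0$, let $\chi=\max(\varphi,u-s)$. Then $\MA(\chi)\ge\nu$ and $-s\le\chi-u\le|u|$. Hence
\begin{align*}
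I(\chi,u)&=\int_X(\chi-u)(\MA(u)-\nu)+\int_X(u-\chi)(\MA(\chi)-\nu)\\
&\le\int_X|u|\MA(u)+s\eta_0\,.
\end{align*}
Since $\sup\chi=0$, it follows that $\int|\chi|\MA(\chi)\le I(\chi)+C\le C(1+I(u)+s\eta_0)$. On $\{\varphi\le-s\}$ we have $\chi\le-s$. So
\[
m(s)\le C\eta_0+C(1+I(u))/s\,.
\]
Choose $\eta_0$ with $C\eta_0\le c_0/2$.
\end{proof}

\subsection{Removing the deep volume}
We keep the notation above.

\begin{lemma}\label{lma:cut}
Let $R>0$. Let $\psi$ be $\omega$-psh with $\varphi\le\psi\le\varphi+T$ and $\psi\le R/4$. Set $\chi=\max(\varphi,-R)$ and $\chi'=\max(\psi,-R)$. Then for $\mathcal G=E$ and for $\mathcal G=\cJ$,
\[
\left|\mathcal G(\psi)-\mathcal G(\varphi)-\mathcal G(\chi')+\m\mathcal G(\chi)\right|\le CT\,m(R/6)\,.
\]
\end{lemma}

\begin{proof}
Write $\Ric\omega$ as a difference of K\"ahler forms. By \eqref{eq:cocycle}, $\mathcal G(\psi)-\mathcal G(\varphi)$ is then a linear combination of integrals of $\psi-\varphi$ against positive mixed products $\Theta(\varphi,\psi)$. The same holds for the pair $(\chi,\chi')$. Both differences $\psi-\varphi$ and $\chi'-\chi$ take values in $[0,T]$.

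The two pairs coincide on the open set $\{\varphi>-R\}$. The measures $\Theta(\varphi,\psi)$ and $\Theta(\chi,\chi')$ have the same total mass, so they give the same mass to $\{\varphi\le-R\}$. It remains to bound this mass.

Let $z=(\chi+\chi')/3$. Then $\Theta(\chi,\chi')\le C\MA(z)$ and $-2R/3\le z\le R/12$. Hence
\[
\{\varphi\le-R\}\subseteq\{\varphi<z-R/4\}\subseteq\{\varphi\le-R/6\}\,.
\]
The comparison principle gives $\MA(z)(\{\varphi\le-R\})\le m(R/6)$.
\end{proof}

The next proposition is the key step. It replaces $\varphi_j$ by a potential of controlled entropy which satisfies a variational inequality without the sup norm.

\begin{proposition}\label{prop:trunc}
Let $\varphi_j$ be $(K,\eps_j)$-critical with weights $q_j$, where $\eps_j\to0$. Let $\lambda_j=\lambda(\varphi_j)$. Then there are $u_j\in\cH$ such that
\[
\|\MA(u_j)-\MA(\varphi_j)\|\to0\,,\qquad H(u_j)+I(u_j)+|E(u_j)|\le C\lambda_j\,,
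\]
and for all $v,w\in\cH$,
\begin{equation}\label{eq:varineq}
M(w)\ge M(u_j)-\|q_j\|_2\,d_2(v,w)-K\,d_1(v,u_j)-o(\lambda_j)\,.
\end{equation}
For each fixed $A$, the error term is uniform in $v$, and uniform in those $w$ with $|w|\le A$ and $\MA(w)\le A\mu$.
\end{proposition}

\begin{proof}
We omit the index $j$, assume that $j$ is large, and normalize $\sup\varphi=0$.

\textbf{Step 1}. We choose the levels. Let $r=\eps^{-1/2}$, $T=r\lambda$ and $\theta_*=\theta(T/2)$. Lemma~\ref{lma:decay} gives $\theta_*\le Cr^{-\gamma}$. By \eqref{eq:identity}, for $s\le r^\gamma\lambda$,
\begin{equation}\label{eq:intm}
\int_0^sm(t)\,\mathrm dt=\int_X\min(|\varphi|,s)F\mu\le(n+1)D(T/2)+s\theta_*\le C\lambda\,.
\end{equation}
Fix $1<\gamma_1<\gamma_2<\gamma$. By \eqref{eq:intm}, there is $R\in[r^{\gamma_1}\lambda,r^{\gamma_2}\lambda]$ with $R\,m(R)\le C\lambda/\log r$. Also $m(R/6)\le C\lambda/R$. Thus
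\begin{equation}\label{eq:small}
\eps(1+T)+R\theta_*+R\,m(R)+T\,m(R/6)=o(\lambda)\,.
\end{equation}

\textbf{Step 2}. We define $u$. Set
\[
\chi=\max(\varphi,-R)\,,\qquad U=\{\varphi>-R\}\setminus\Lambda_{T/2}\,,\qquad\theta'=1-\int_UF\mu\le\theta_*+m(R)\,.
\]
Let $u$ be the bounded solution of
\[
\MA(u)=(\mathbf 1_UF+\theta')\mu\,,\qquad E(u)=E(\chi)\,.
\]
Then $\|\MA(u)-\MA(\varphi)\|\le2\theta'\to0$. By (G5), it suffices to prove the estimates for this $u$.

We have $\int|\chi|\MA(\chi)=\int_0^Rm\le C\lambda$. So $I(\chi)$ and $|E(\chi)|$ are $O(\lambda)$. The measure $\nu=\MA(\chi)-\mathbf 1_UF\mu$ is positive and has mass $\theta'$. With $u'=u-\sup u$, we get
\[
I(u,\chi)=\theta'\int_X(\chi-u')\mu+\int_X(u'-\chi)\,\nu\le(C+R)\theta'=o(\lambda)\,.
\]
Hence $I(u)\le C\lambda$, and Lemma~\ref{lma:holder} gives
\begin{equation}\label{eq:uchi}
d_1(u,\chi)+|\cJ(u)-\cJ(\chi)|=o(\lambda)\,.
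\end{equation}

By convexity of $t\log t$,
\begin{equation}\label{eq:Hu}
H(u)\le\int_UF\log F\,\mu-(1-\theta')\log(1-\theta')\le\int_UF\log F\,\mu+\theta'\,.
\end{equation}
Since $X\setminus U\subseteq\{\varphi\le-T/2\}$, we have $\mu(X\setminus U)\to0$. As $t\log t\ge-1$, Lemma~\ref{lma:decay} now gives $H(u)\le C\lambda$.

\textbf{Step 3}. We compare K-energies. Let $\MA(w)=F_w\mu$ with $F_w\le A$ and $|w|\le A$. Set $w'=w+A\ge0$ and $\psi=P(\varphi+T,w')$, and let $\Lambda=\{\psi=\varphi+T\}$. Since $\psi\le\psi_{T-2A}+2A$, we have $\Lambda\subseteq\Lambda_{T/2}$. Let $\Omega=\{\psi=w'\}\setminus\Lambda$. By (G2),
\[
\int_{X\setminus\Omega}F_w\mu=\int_\Lambda F\mu\le\theta_*\,,
\]
\[
H(\varphi)-H(\psi)=\int_{X\setminus\Lambda}F\log F\,\mu-\int_\Omega F_w\log F_w\,\mu\,.
\]
As $|F_w\log F_w|\le C_A\sqrt{F_w}$, the last integral equals $H(w)+O(\sqrt{\theta_*})$. By \eqref{eq:Hu}, we obtain
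\begin{equation}\label{eq:Hsplit}
H(u)-H(w)\le H(\varphi)-H(\psi)+o(1)\,.
\end{equation}

Let $\chi'=\max(\psi,-R)\le w'$. This function equals $\psi$ on a neighbourhood of $\Omega$. So $\MA(\chi')$ gives mass at most $\theta_*$ to $\{\chi'<w'\}$. Therefore both $I(\chi',w')$ and $E(w')-E(\chi')$ lie between $0$ and
\[
\int_X(w'-\chi')\MA(\chi')\le(R+2A)\theta_*=o(\lambda)\,.
\]
Now Lemma~\ref{lma:holder}, Lemma~\ref{lma:cut}, \eqref{eq:small} and \eqref{eq:uchi} give
\begin{equation}\label{eq:Gsplit}
\mathcal G(\psi)-\mathcal G(\varphi)=\mathcal G(w')-\mathcal G(u)+o(\lambda)\,,\qquad\mathcal G=E,\cJ\,.
\end{equation}
Let $y=\xi_\varphi(\psi)=\min(\xi_\varphi(w'),T)$. Combining \eqref{eq:Hsplit} and \eqref{eq:Gsplit} with \eqref{eq:critical}, we find
\begin{equation}\label{eq:Msplit}
M(u)-M(w)\le\int_Xqy\,\MA(\varphi)+o(\lambda)\,.
\end{equation}

\textbf{Step 4}. We estimate the last integral. In this step, norms are taken with respect to $\MA(w)$, except for $\|q\|_2$.

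Set $z=-\xi_{w'}(\varphi)$ and $z'=-\xi_{w'}(\chi)=A-\xi_w(\chi)$. By (G1), $\tilde y=\min(z,T)$ has the same law as $y$. We have $z'\le z$ and $z'\le R+2A$, and the set $\{z\ge T\}$ has measure at most $\theta_*$. So $\|(z'-\tilde y)_+\|_{L^1}=o(\lambda)$. By \eqref{eq:Gsplit} for $E$, the integrals of $z'$ and $\tilde y$ differ by $o(\lambda)$. Hence $\|z'-\tilde y\|_{L^1}=o(\lambda)$. By (G3) and \eqref{eq:uchi}, we conclude that
\[
\tilde y-A=-\xi_w(v)+e\,,\qquad\|e\|_{L^1}\le d_1(v,u)+o(\lambda)\,.
\]

Write the conditional expectation of $q$ given $y$ as $Q(y)$. Then $Q(\tilde y)$ has mean zero, is bounded by $K$, and has $L^2$ norm at most $\|q\|_2$. Thus
\[
\int_Xqy\,\MA(\varphi)=\int_XQ(\tilde y)(\tilde y-A)\MA(w)\le\|q\|_2\,d_2(v,w)+Kd_1(v,u)+o(\lambda)\,.
\]
Together with \eqref{eq:Msplit}, this proves \eqref{eq:varineq}.
\end{proof}

\subsection{Smoothing}\label{subsec:smooth}

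\begin{lemma}\label{lma:degree}
There is $K_1=K_1(X,\omega)$ with the following property. Let $K'\ge K_1$ and $0<\eta\le1$. Let $u\in\cH$ with $H(u)+I(u)+|E(u)|\le A$. Then there is $\psi\in\cH$ with $E(\psi)=E(u)$ such that
\[
M(\psi)+K'\big(d_1(\psi,u)-\eta\big)\le M(u)\,,\qquad\omega_\psi\ge C^{-1}\omega\,,\qquad\|\psi\|_{W^{4,p}}\le C_p
\]
for all $p<\infty$. The constants depend only on $(X,\omega)$, $A$, $K'$ and $p$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of $C^2$ potentials $\psi$ with $\omega_\psi>0$ and $E(\psi)=E(u)$, with the $C^2$ topology. For $\psi\in\mathcal P$, the function $\xi_\psi(u)$ has mean $0$ and $L^1$ norm $d_1(\psi,u)$ with respect to $\MA(\psi)$.

This function depends continuously on $\psi$ in $L^1$. Indeed, if $\psi_i\to\psi$, then the geodesics converge uniformly. By convexity in time, $\limsup\xi_{\psi_i}(u)\le\xi_\psi(u)$ pointwise. These functions are uniformly bounded and have mean zero, which gives convergence in $L^1$.

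For each $\psi\in\mathcal P$, choose a smooth function $\sigma$ with $|\sigma|\le1$ and
\begin{equation}\label{eq:pseudo}
-\int_X\sigma\,\xi_\psi(u)\,\MA(\psi)>d_1(\psi,u)-\eta\,.
\end{equation}
This condition is open in $\psi$ and convex in $\sigma$. Patch these choices by a partition of unity on $\mathcal P$, and subtract the mean. We get a continuous map $\sigma:\mathcal P\to C^\infty(X)$ which satisfies \eqref{eq:pseudo}, with $|\sigma(\psi)|\le2$ and $\int\sigma(\psi)\MA(\psi)=0$.

Choose $b>0$ such that $\beta=\Ric\omega+b\omega>0$. In the notation of (G4), consider the equation
\begin{equation}\label{eq:path}
s_r(\psi)=\tau K'\sigma(\psi)\,,\qquad\psi\in\mathcal P\cap\cH\,,
\end{equation}
where $(r,\tau)$ runs along the two segments $(1,0)\to(1,1)\to(0,1)$. By (G4) and \eqref{eq:pseudo}, every solution satisfies
\begin{equation}\label{eq:apriori}
M_r(\psi)+\tau K'\big(d_1(\psi,u)-\eta\big)\le M_r(u)\,.
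\end{equation}
On the first segment, $M_1=H+b(E_\omega-nE)\ge H$, by \eqref{eq:Eomega} and the concavity of $E$. On the second segment,
\[
M_r(\psi)\ge H(\psi)-C(1+I(\psi))\ge H(\psi)-K_1d_1(\psi,u)-C(1+A)
\]
for a suitable $K_1$. In both cases, \eqref{eq:apriori} bounds $H(\psi)$ in terms of $A$ and $K'$. So (K3) gives the stated bounds for all solutions of \eqref{eq:path}. In particular, the solutions lie in a compact subset of $\mathcal P$.

It remains to find a solution for $(r,\tau)=(0,1)$. Let $\mathcal B$ be the space of $f\in C^{3,\alpha}(X)$ with $\int f\mu=0$. For $f\in\mathcal B$, Yau's theorem gives a unique $\psi=\psi_f\in\mathcal P$ with $\MA(\psi)$ proportional to $e^f\mu$. Define $\mathcal T_{r,\tau}f\in\mathcal B$ by
\[
\Delta_\psi(\mathcal T_{r,\tau}f)=\tr_{\omega_\psi}(\Ric\omega-r\beta)-\bar S+r\bar\beta-\tau K'\sigma(\psi)\,.
\]
This is solvable because the right-hand side has mean zero.

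If $f$ ranges over a bounded set, then $\psi_f$ is bounded in $C^{5,\alpha}$ and relatively compact in $\mathcal P$. So $\sigma(\psi_f)$ is bounded in $C^\infty$, and $\mathcal T_{r,\tau}$ is a compact homotopy. Its fixed points are smooth by elliptic regularity, and they correspond to the solutions of \eqref{eq:path}. By the bounds above and the Schauder estimates, they form a bounded subset of $\mathcal B$.

Finally, $\mathcal T_{1,0}f=b\psi_f+\mathrm{const}$. By the maximum principle, the only fixed point of $t\mathcal T_{1,0}$ is $0$, for every $t\in[0,1]$. Hence the Leray--Schauder degree is $1$, and $\mathcal T_{0,1}$ has a fixed point. The required inequality is \eqref{eq:apriori}.
\end{proof}

\begin{theorem}\label{thm:local}
Let $\varphi_j$ be $(K,\eps_j)$-critical with weights $q_j$, where $\eps_j\to0$. Assume that $\lambda(\varphi_j)$ is bounded. Then along a subsequence, $\|\MA(\varphi_j)-\MA(\psi)\|\to0$, where $\psi\in W^{4,p}$ for all $p<\infty$, $\omega_\psi>0$, and
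\[
\|S(\psi)-\bar S\|_{L^2(\MA(\psi))}\le\limsup_{j\to\infty}\|q_j\|_2\,.
\]
If the background varies with $j$, then $\psi$ is a potential for the limiting background.
\end{theorem}

\begin{proof}
Take $u_j$ from Proposition~\ref{prop:trunc}. Apply Lemma~\ref{lma:degree} to $u_j$ with $\eta=1/j$ and a fixed $K'>\max(K,K_1)$. Call the resulting potentials $w_j$. They are bounded in $C^2$, so we can use \eqref{eq:varineq} with $v=w=w_j$. This gives
\[
M(w_j)+K'\big(d_1(w_j,u_j)-1/j\big)\le M(u_j)\le M(w_j)+Kd_1(w_j,u_j)+o(1)\,.
\]
Hence $d_1(w_j,u_j)\to0$ and $M(u_j)-M(w_j)\to0$. By Lemma~\ref{lma:holder}, $H(u_j)-H(w_j)\to0$, and $\MA(u_j)-\MA(w_j)\to0$ weakly.

Pass to a subsequence such that $w_j\to\psi$ in $C^3$. Write $\MA(w_j)=e^{f_j}\mu$, so that $f_j$ converges uniformly. The entropy of $\MA(u_j)$ relative to $\MA(w_j)$ equals
\[
H(u_j)-H(w_j)-\int_Xf_j\big(\MA(u_j)-\MA(w_j)\big)\,,
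\]
which tends to $0$. By Pinsker's inequality, $\|\MA(u_j)-\MA(w_j)\|\to0$. This proves the convergence.

Let $\zeta$ be smooth and let $t>0$ be small. Apply \eqref{eq:varineq} with $v=w_j$ and $w=w_j+t\zeta$, and bound $d_2(v,w)$ by the length of the linear segment. Letting $j\to\infty$, we get
\[
M(\psi+t\zeta)\ge M(\psi)-\limsup_{j\to\infty}\|q_j\|_2\int_0^t\|\zeta\|_{L^2(\MA(\psi+s\zeta))}\,\mathrm ds\,.
\]
Divide by $t$ and let $t\to0$. Since $\zeta$ is arbitrary, the bound on $S(\psi)-\bar S$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Truncate $S(\varphi_j)-\bar S$ to $[-K,K]$ and subtract the mean. The resulting function is a weight for which $\varphi_j$ is $(2K,\eps_j)$-critical, with $\eps_j\to0$. The scales are bounded, by \eqref{eq:alpha} and uniform integrability. Now apply Theorem~\ref{thm:local}, and then Lemma~\ref{lma:tensor} with $\omega_\psi$ as reference metric. If $K=0$, then $S(\psi)=\bar S$, so $\psi$ is smooth by elliptic regularity.
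\end{proof}

\section{Proof of the main theorems}

\subsection{An abstract version}
We call $\phi_j\in\cE^2$ \emph{minimizing} if $Ca(\phi_j)\to\inf_{\cE^2}Ca$. Let $\delta\ge0$ be a function on probability measures which is continuous for total variation. We write $\delta(\phi)=\delta(\MA(\phi))$.

\begin{proposition}\label{prop:abstract}
Assume the following.
\begin{enumerate}
\item Some minimizing sequence $v_j$ satisfies $\delta(v_j)\to0$.
\item There is $\delta_0>0$ such that every minimizing sequence with $\delta(\phi_j)\le\delta_0$ has a subsequence along which $\delta\to0$.
\end{enumerate}
Then $\delta(\phi_j)\to0$ for every minimizing sequence.
\end{proposition}

\begin{proof}
Otherwise, by (2), there is a minimizing sequence with $\delta(\phi_j)>\delta_0$ for all $j$. By Lemma~\ref{lma:sublevel}, we can join $\phi_j$ to $v_j$ by a path on which $Ca\le\inf Ca+o(1)$ and $\delta$ is continuous. For large $j$, this path contains a point with $\delta=\delta_0$. These points form a minimizing sequence that contradicts (2).
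\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Assume that $\omega$ is extremal. Set $B=Ca(0)$ and $K=1+\|S(0)-\bar S\|_\infty$. The Calabi flow $\ell_t$ starting from $0$ is obtained by pulling back $\omega$ along the flow of the extremal vector field. Hence
\begin{equation}\label{eq:ell}
E(\ell_t)=0\,,\qquad M(\ell_t)=-B^2t\,,\qquad d_2(0,\ell_t)\le Bt\,,\qquad|\ell_t|\le(K-1)t\,.
\end{equation}
Taking $v=\ell_t$ in \eqref{eq:slope} and letting $t\to\infty$, we see that $B=\inf_{\cE^2}Ca=\inf_{\cH}Ca$.

\begin{lemma}\label{lma:mincrit}
Let $\phi_j\in\cE^2$ be minimizing. For large $j$, there are $(K,\eps_j)$-critical potentials $\varphi_j\in\cH$ with weights $q_j$, such that
\[
\eps_j\to0\,,\qquad\|\MA(\varphi_j)-\MA(\phi_j)\|\to0\,,\qquad\limsup_{j\to\infty}\|q_j\|_2\le B\,.
\]
\end{lemma}

\begin{proof}
Fix $j$, and set $B'=Ca(\phi_j)$ and $\eta=1/j$. Take $\varphi$ from Lemma~\ref{lma:sublevel}(3), and add a constant so that $E(\varphi)=0$. Norms and inner products in this proof are those of $L^2(\MA(\varphi))$.

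Let $q=\tau^{-1}\xi_\varphi(\ell_\tau)$. This function has mean zero. By \eqref{eq:ell}, we can choose $\tau\ge1$ so large that
\[
|q|\le K\,,\qquad\|q\|_2\le B+\eta\,,\qquad M(\ell_\tau)-M(\varphi)\le-(B^2-\eta)\tau\,.
\]

Let $\psi\in\cH$, $y=\xi_\varphi(\psi)$, $t>0$ and $s=t/(t+\tau)$. Let $v$ be the point with parameter $s$ on the geodesic from $\psi$ to $\ell_\tau$. The CAT(0) inequality and (G3) give
\[
d_2(\varphi,v)^2\le(1-s)\|y\|_2^2+s\|\tau q\|_2^2-s(1-s)\|y-\tau q\|_2^2=(1-s)^2\|y+tq\|_2^2\,.
\]
By convexity, $M(v)\le(1-s)M(\psi)+sM(\ell_\tau)$. Insert both bounds into the inequality of Lemma~\ref{lma:sublevel}(3), and divide by $1-s$. We get
\[
M(\psi)-M(\varphi)\ge(B^2-\eta)t-B'\|y+tq\|_2-\eta(1+t)\,.
\]
Since $B'\|y+tq\|_2\le tB'^2/2+\|y+tq\|_2^2/(2t)$, this implies
\[
M(\psi)-M(\varphi)\ge-\langle q,y\rangle-\eta-at-\frac{\|y\|_2^2}{2t}\,,\qquad a=2\eta+\frac{B'^2+(B+\eta)^2}2-B^2\,.
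\]
Optimize in $t$ and use $\|y\|_2\le\|\psi-\varphi\|_\infty$. We obtain \eqref{eq:critical} with $\eps=\max(\eta,\sqrt{2a})$, which tends to $0$ as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
\[
\delta(\phi)=\inf_{g\in G}\|g^*\MA(\phi)-\mu\|\,.
\]
By Lemma~\ref{lma:tensor}, it suffices to check the assumptions of Proposition~\ref{prop:abstract}. The first one holds with $v_j=0$.

For the second, let $\delta_0=\eta_0/2$, with $\eta_0$ from Lemma~\ref{lma:scale}. Let $\phi_j$ be minimizing with $\delta(\phi_j)\le\delta_0$, and take $\varphi_j$ from Lemma~\ref{lma:mincrit}. After applying elements of $G$, we have $\|\MA(\varphi_j)-\mu\|\le\eta_0$ for large $j$. So $\lambda(\varphi_j)$ is bounded, and Theorem~\ref{thm:local} gives a subsequential limit $\psi$. It satisfies $\|S(\psi)-\bar S\|_{L^2(\MA(\psi))}\le B$. We have to show that $\delta(\psi)=0$.

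Choose $\psi^i\in\cH$ converging to $\psi$ in $W^{4,p}$, where $p>2n$. Then $Ca(\psi^i)\to B$. Let $\psi^i_t$ be their Calabi flows. By (K4), for each small $t>0$, a subsequence of $\psi^i_t$ converges smoothly to some $\psi_t\in\cH$ with $Ca(\psi_t)\le B$. Thus $\psi_t$ is extremal, and $\delta(\psi_t)=0$ by (K1). The speed of the flow is $Ca$, so $d_2(\psi,\psi_t)\le Bt$. Since $Ca$ is lsc, Lemma~\ref{lma:sublevel}(2) applies as $t\to0$ and gives $\delta(\psi)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quant}}
Assume that $\omega$ is cscK. We first prove a qualitative statement. Its hypothesis is weaker than $Ca(\varphi_j)\to0$, so we use coercivity in place of connectedness.

\begin{proposition}\label{prop:L1}
Let $\varphi_j\in\cH$ with $\int_X|S(\varphi_j)-\bar S|\MA(\varphi_j)\to0$. Then there are $g_j\in G$ with $\|g_j^*\MA(\varphi_j)-\mu\|\to0$.
\end{proposition}

\begin{proof}
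The $\varphi_j$ are $(0,\eps_j)$-critical with $\eps_j\to0$. After applying elements of $G$, we may assume that
\[
\lambda_j:=\lambda(\varphi_j)\le2\inf_{g\in G}\lambda(g\cdot\varphi_j)\,.
\]
Take $u_j$ from Proposition~\ref{prop:trunc}. By \eqref{eq:varineq} with $w=0$, we have $M(u_j)\le o(\lambda_j)$. By (K2), there are $g_j\in G$ with $I(g_j\cdot u_j)\le C+o(\lambda_j)$. Total variation is $G$-invariant, so Lemma~\ref{lma:scale} applies to $g_j\cdot\varphi_j$ and $g_j\cdot u_j$. It gives
\[
\lambda_j\le2\lambda(g_j\cdot\varphi_j)\le C+o(\lambda_j)\,.
\]
Hence $\lambda_j$ is bounded. By Theorem~\ref{thm:local}, every subsequence of $\MA(\varphi_j)$ has a further subsequence converging to the volume form of a cscK metric. We conclude by (K1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Let $e(\varphi)$ denote the integral in the theorem. By Lemma~\ref{lma:tensor}, it suffices to prove $\inf_g\mathsf h(g\cdot\varphi)^2\le Ce(\varphi)$. Suppose that this fails. Then there are $\varphi_j\in\cH$ with
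\[
e(\varphi_j)<j^{-1}\inf_{g\in G}\mathsf h(g\cdot\varphi_j)^2\,.
\]
In particular, $e(\varphi_j)\to0$. By Proposition~\ref{prop:L1}, we may assume that $\|\MA(\varphi_j)-\mu\|\to0$.

Let $\mathcal D=\bar\partial\nabla^{1,0}$, and let $\mathcal K$ be the space of real functions of mean zero in $\ker\mathcal D$. For $k\in\mathcal K$, let $g_k\in G$ be the time-one flow of $\nabla k$. Consider the maps $\mathcal K\to\mathcal K^*$ which send $k$ to the functional $k'\mapsto\int(k'\circ g_k)\MA(\varphi_j)$. They converge in $C^1_{\mathrm{loc}}$ to a map which vanishes at $0$ and has invertible differential there. So after applying elements of $G$ that tend to the identity, we may also assume that
\begin{equation}\label{eq:gauge}
\int_Xk\,\MA(\varphi_j)=0\qquad\text{for all }k\in\mathcal K\,.
\end{equation}

Normalize $\sup\varphi_j=0$. Then $\varphi_j\to0$ in $L^1$, by Lemma~\ref{lma:tensor}. We now omit the index $j$ and use the notation of Section~\ref{sec:compact}. Unless stated otherwise, $L^p$ norms refer to $\mu$. Let $\Phi(t)=t\log t-t+1$, and define $h>0$ by
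\[
h^2=\int_{X\setminus\Lambda_2}\Phi(F)\mu+\theta(2)+\mu(\Lambda_2)\,.
\]
Since $\Phi(t)\ge(\sqrt t-1)^2$, we have $\mathsf h(\varphi)\le h$. Hence $e(\varphi)=o(h^2)$. Also $m(s)\to0$ for each $s>0$, so $D(2)\to0$. By \eqref{eq:bulk}, it follows that $h\to0$.

\textbf{Step 1}. We show that for each fixed $s\in(0,1]$,
\begin{equation}\label{eq:tail}
m(s)+\mu(\{\varphi\le-s\})=o(h^2)\,.
\end{equation}

Let $u=\max(\varphi,-1)$ and $\bar u=\int u\mu$, so that $\bar u\to0$. Write $\sqrt F=1+hr$, where $\|r\|_{L^2}\le1$. Then
\[
I(u)=\int_X(u-\bar u)(1-F)\mu\le2h\|u-\bar u\|_{L^2}+h^2\,.
\]
On the other hand, $\|\nabla u\|_{L^2}^2\le CI(u)$. By the Sobolev inequality, there is $a=a(n)>0$ such that
\begin{equation}\label{eq:sob}
I(u)\le Ch^2\,,\qquad\|u-\bar u\|_{L^{2+2a}}\le Ch\,.
\end{equation}
Thus $\mu(\{\varphi\le-s\})\le C_sh^{2+2a}$. As $F\le2+2h^2r^2$, we also get $\theta(1)\le m(1)\le Ch^2$.

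Now apply \eqref{eq:flux} between the levels $1$ and $2$. Let $\alpha=\alpha_0a/(1+a)$. By Young's inequality $\alpha|w|F\le\Phi(F)+e^{\alpha|w|}$, H\"older's inequality and \eqref{eq:alpha},
\[
\theta(2)^{1/\gamma}\le Ch^2+C\mu(\Lambda_1)^{1/(1+a)}+(n+1)\theta(1)\le Ch^2\,.
\]
Since $\gamma>1$, this gives $\theta(2)=o(h^2)$. Finally, for any $N>0$ we have $NF\le\Phi(F)+e^N$. So
\[
m(s)\le\theta(2)+N^{-1}h^2+N^{-1}e^N\mu(\{\varphi\le-s\})\,.
\]
This proves \eqref{eq:tail}.

\textbf{Step 2}. We show that
\begin{equation}\label{eq:step2}
h^2+\cJ(u)\le o(h^2)\,.
\end{equation}

By \eqref{eq:basic} and \eqref{eq:tail}, $H(\varphi)-H(\psi_2)=h^2+o(h^2)$. Let $\chi'=\max(\psi_2,-1)$. As in Step~3 of Proposition~\ref{prop:trunc},
\[
|E(\chi')|\le\int_X|\chi'|\MA(\chi')\le\theta(2)\,.
\]
Since $\chi'\le0$, \eqref{eq:Eomega} gives $|\cJ(\chi')|\le C\theta(2)$. By Lemma~\ref{lma:cut} with $R=1$, we conclude that
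\[
M(\varphi)-M(\psi_2)=h^2+\cJ(u)+o(h^2)\,.
\]

The function $\psi_2+\bar u-\varphi$ is bounded by $3$. It equals $\bar u-u$ outside $\{\psi_2<0\}\cup\{\varphi<-1\}$. This set has $\mu$-measure $o(h^2)$, because $\mu(\{\psi_2<0\})\le\theta(2)$ by (G2). Moreover, $\MA(\varphi)+\MA(\psi_2)\le(5+4h^2r^2)\mu$. By \eqref{eq:sob}, it follows that $d_2(\varphi,\psi_2+\bar u)\le Ch$.

So $y=\xi_\varphi(\psi_2+\bar u)$ satisfies $|y|\le3$ and $\|y\|_{L^2(\MA(\varphi))}\le Ch$. Apply (G4), and split $X$ according to whether $|S(\varphi)-\bar S|\le1$. We get
\[
M(\varphi)-M(\psi_2)\le\int_X(S(\varphi)-\bar S)\,y\,\MA(\varphi)\le Ch\sqrt{e(\varphi)}+Ce(\varphi)=o(h^2)\,.
\]
This proves \eqref{eq:step2}.

\textbf{Step 3}. We linearize. After passing to a subsequence, $r$ converges weakly in $L^2$ to some $r_\infty$. By Rellich's theorem, we may also assume that $(u-\bar u)/h$ converges strongly in $L^2$ to some $u_\infty$.

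We have $F-1=2hr+h^2r^2$. So $r_\infty$ has mean zero, and it is orthogonal to $\mathcal K$ by \eqref{eq:gauge}. Let $v\in W^{2,2}$ be the solution of $\Delta v=2r_\infty$ with mean zero, where $\Delta=\tr_\omega\ddc$.

Note that $\Phi(t)/(\sqrt t-1)^2\to2$ as $t\to1$, and that $F\to1$ in measure. Cutting off $r$ on sets whose measure tends to $0$ does not change its weak limit. So weak lower semicontinuity and the definition of $h$ give
\begin{equation}\label{eq:lsc}
\tfrac12\|\Delta v\|_{L^2}^2=2\|r_\infty\|_{L^2}^2\le1\,.
\end{equation}

Let $\zeta$ be smooth. Then $\MA(h\zeta)=(1+h\Delta\zeta+O(h^2))\mu$, while $\|\MA(u)-F\mu\|\le2m(1)=o(h^2)$. Therefore
\[
\frac{I(u,h\zeta)}{h^2}=\int_X\Big(\frac{u-\bar u}h-\zeta\Big)(\Delta\zeta-2r)\mu-\int_X(u-\bar u-h\zeta)r^2\mu+o(1)\,.
\]
The last integral tends to $0$. Indeed, its part over $\{\varphi>-s\}$ is at most $s+o(1)$ in absolute value, and its part over $\{\varphi\le-s\}$ is $o(1)$ by \eqref{eq:tail}. Hence
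\[
h^{-2}I(u,h\zeta)\to\int_X(u_\infty-\zeta)\Delta(\zeta-v)\,\mu\,.
\]
This limit tends to $0$ as $\zeta\to v$ in $W^{2,2}$.

Since $\omega$ is cscK, $\cJ(t\zeta)=t^2Q(\zeta)+o(t^2)$ for a quadratic form $Q$ that is continuous on $W^{1,2}$. For the same reason, Lemma~\ref{lma:holder}(1) gives $|\cJ(u)-\cJ(h\zeta)|\le C\rho(u,h\zeta)$. Divide by $h^2$, let $j\to\infty$, and then let $\zeta\to v$. Using \eqref{eq:sob}, we find $\cJ(u)/h^2\to Q(v)$. So \eqref{eq:step2} becomes
\begin{equation}\label{eq:final}
1+Q(v)\le0\,.
\end{equation}

The second variation formula for $M$ at a cscK metric reads
\[
\tfrac12\|\Delta v\|_{L^2}^2+Q(v)=\tfrac12\|\mathcal Dv\|_{L^2}^2\,.
\]
By \eqref{eq:lsc} and \eqref{eq:final}, we get $v\in\mathcal K$. But $\Delta v$ is orthogonal to $\mathcal K$, so $\int v\Delta v\,\mu=0$ and $v=0$. This contradicts \eqref{eq:final}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:jump}}
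For large and divisible $k$, embed $X$ and $X_0$ in $\mathbb P^N$ by the complete linear systems of $kL$ and $kL_0$. Let $\Gamma=\mathrm{SL}(N+1,\mathbb C)$, and let $O$ be the $\Gamma$-orbit of $X$ in the Hilbert scheme. Then $X_0\in\overline O$. The stabilizer $\Gamma_0$ of $X_0$ is reductive by the Matsushima--Lichnerowicz theorem.

Extending a potential of $\omega_0$, we obtain a smooth closed $(1,1)$-form $\Omega\in k^{-1}c_1(\mathcal O(1))$ on $\mathbb P^N$ with $\Omega|_{X_0}=\omega_0$. Let $\mathcal U$ be a small compact neighbourhood of $X_0$ in $\overline O$. Then every $W\in\mathcal U$ is smooth and embedded by a complete linear system, and $\Omega|_W$ is K\"ahler. Nearest point projection identifies $W$ with $X_0$. In this way, the pairs $(W,\Omega|_W)$ form a set of K\"ahler structures on $X_0$ which is compact in the smooth topology.

The next lemma is a local form of the uniqueness theorem of \cite{CS14}. We include the usual slice argument for completeness, compare \cite{LWX19}.

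\begin{lemma}\label{lma:slice}
If $\mathcal U$ is small enough, every $W\in\mathcal U$ that has a cscK metric in $c_1(\mathcal O_W(1))$ lies in $\Gamma\cdot X_0$.
\end{lemma}

\begin{proof}
Embed the Hilbert scheme equivariantly in a projective space $\mathbb P(\mathbb V)$. Let $y\in\mathbb V$ lift $X_0$. Choose a $\Gamma_0$-stable complement $\mathbb V'$ of $\mathbb Cy+\mathrm{Lie}(\Gamma)y$. Then $\Sigma=\{[y+e]:e\in\mathbb V'\}$ is a linear representation of $\Gamma_0$ with origin $X_0$. There is an invariant Zariski neighbourhood $\Sigma'$ of the origin such that $\Gamma\times^{\Gamma_0}\Sigma'\to\mathbb P(\mathbb V)$ is \'etale. So $O\cap\Sigma'$ is a finite union of $\Gamma_0$-orbits.

\'Etale maps are open. Hence each $W\in\overline O$ near $X_0$ is $\Gamma$-equivalent to a point $W'\in\Sigma'$ near the origin, lying in the closure of one of these finitely many orbits. If $\mathcal U$ is small, that closure contains the origin. Then all invariant polynomials on $\Sigma$ take the same value at $W'$ and at the origin. By the Hilbert--Mumford criterion, a one-parameter subgroup of $\Gamma_0$ degenerates $W'$ to $X_0$.

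The Donaldson--Futaki invariant of this test configuration vanishes, since $X_0$ is cscK. By (K2), it is a product. Hence $W\in\Gamma\cdot X_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
Let $\mu_W$ be the normalized volume form of $\Omega|_W$, and fix a metric on $\mathcal U$. For $\phi\in\cE^2$, set
\[
\delta(\phi)=\inf_\iota\Big(\operatorname{dist}(\iota(X),X_0)+\|\iota_*\MA(\phi)-\mu_{\iota(X)}\|\Big)\,,
\]
where $\iota$ runs over the embeddings by $|kL|$ with $\iota(X)\in\mathcal U$. We check the assumptions of Proposition~\ref{prop:abstract}.

If $\iota_j(X)\to X_0$, then the metrics $\iota_j^*\Omega$ satisfy $Ca\to0$ and $\delta\to0$. So $\inf Ca=0$ and the first assumption holds.

Choose $\eta_0$ as in Lemma~\ref{lma:scale} for $K=0$, uniformly over $\mathcal U$, and let $\delta_0=\eta_0/2$. Let $\phi_j$ be minimizing with $\delta(\phi_j)\le\delta_0$. By Lemma~\ref{lma:sublevel}(3), there are $(0,\eps_j)$-critical $\varphi_j\in\cH$ with $\eps_j\to0$ and $\|\MA(\varphi_j)-\MA(\phi_j)\|\to0$. For large $j$, choose $\iota_j$ with $W_j=\iota_j(X)\in\mathcal U$ and
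\[
\|\iota_{j*}\MA(\varphi_j)-\mu_{W_j}\|\le\eta_0\,.
\]
Pass to a subsequence such that $W_j\to W\in\mathcal U$.

With respect to the backgrounds $(W_j,\Omega|_{W_j})$, the scales are bounded. By Theorem~\ref{thm:local}, a subsequence of the volume forms converges in total variation to that of a cscK metric $\omega_W$ on $W$. By Lemma~\ref{lma:slice}, some $g\in\Gamma$ maps $W$ to $X_0$. By (K1), we can arrange that $g_*\omega_W=\omega_0$. Here we use that, by the Lichnerowicz decomposition, every element of $\Aut_0(X_0)$ is the product of an isometry and an element of $\Gamma_0$. The embeddings $g\circ\iota_j$ now show that $\delta(\phi_j)\to0$ along the subsequence. This is the second assumption.

Thus $\delta\to0$ along every minimizing sequence. For smooth $\omega_j$, choose embeddings that almost realize the infimum. Compose them with nearest point projection to $X_0$, and let $f_j$ be the inverse maps. Then $f_j^*J\to J_0$ smoothly, and the volume forms converge in $L^1$. The metrics converge in $L^1$ by Lemma~\ref{lma:tensor}, applied to the backgrounds $\Omega|_{\iota_j(X)}$.
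\end{proof}

\section{Further remarks and conjectures}

\subsection{The topology of convergence}
The following example shows that Theorem~\ref{thm:main} cannot be upgraded to convergence in $d_1$, to uniform convergence of potentials, or to Gromov--Hausdorff convergence.

\begin{proposition}\label{prop:example}
Assume that $\omega$ is extremal and $n\ge3$. There is a minimizing sequence $\varphi_j\in\cH$ with $\omega_{\varphi_j}\to\omega$ in $L^1$, such that $I(\varphi_j)$, $H(\varphi_j)$ and the diameter of $\omega_{\varphi_j}$ all tend to $\infty$.
\end{proposition}

\begin{proof}
Near a point, write $\omega=\ddc(|z|^2+O(|z|^4))$, and cut off the remainder at scale $r$. We obtain a metric of uniformly bounded curvature which is flat on $\{|z|^2\le4r^2\}$ and equals $\omega$ outside a ball of radius $O(r)$.

Let $\Theta$ be a smooth positive function on $(0,\infty)$ with $\Theta(x)=x$ outside $(1,3)$. On the flat ball, replace $|z|^2$ by the radial potential $p(\log|z|^2)$, where
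\[
p'=r^2x\,,\qquad x'=\Theta(x)\,,\qquad p(t)=e^t\ \text{ for }e^t\ge3r^2\,.
\]
This defines a smooth K\"ahler metric $\omega_\varphi\in[\omega]$. The region $\{x\le3\}$ has volume $O(r^{2n})$. Up to a normalizing constant, the scalar curvature there is
\[
r^{-2}\left(\frac{n(n-1)}x-x^{1-n}\frac{\mathrm d^2}{\mathrm dx^2}\big(x^{n-1}\Theta\big)\right).
\]
So as long as $\Theta$ stays bounded in $C^2([1,3])$,
\[
Ca(\varphi)^2\le Ca(0)^2+O(r^{2n-4})\,,\qquad\|\MA(\varphi)-\mu\|=O(r^{2n})\,.
\]

Now fix $r$, and let $\Theta$ converge in $C^2$ to a function with a double zero at $x=2$. Then $\int_1^3\Theta^{-1/2}\,\mathrm dx\to\infty$, so the diameter tends to $\infty$. Also $\int_1^3x\Theta^{-1}\,\mathrm dx\to\infty$, so $\varphi-\sup\varphi\to-\infty$ uniformly on $\{x\le1\}$. This region has fixed positive volume for $\omega_\varphi$, so $I(\varphi)\to\infty$. By \eqref{eq:alpha} and Young's inequality, $H(\varphi)\to\infty$ as well. It remains to take a diagonal sequence with $r\to0$ and to apply Lemma~\ref{lma:tensor}.
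\end{proof}

\subsection{Open problems}
We have proved a rate of convergence only in the cscK case. The Hessian of the Calabi functional suggests the following extension.

\begin{conjecture}
If $\omega$ is extremal, there is a constant $C$ such that for all $\varphi\in\cH$,
\[
\inf_{g\in G}\|g^*\omega_\varphi-\omega\|_{L^1}^2\le C\left(Ca(\varphi)^2-Ca(0)^2\right).
\]
\end{conjecture}

Our results also leave open the cases of Donaldson's picture where the limit is singular, or is a non-cscK extremal metric on a different complex manifold. Proposition~\ref{prop:abstract} holds in every K\"ahler class. So whenever one minimizing sequence is known to have such a limit, it reduces the convergence of all the others to a compactness statement near that limit.

\end{document}
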